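\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{TransplantationTheorem}{Transplantation Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Smooth convex drums with the same frequencies]{On smooth convex drums with the same frequencies -- Transplantation along Hopf fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 24$, we construct non-congruent strictly convex Euclidean domains with real-analytic boundary that have the same set of Dirichlet eigenvalues. They also have the same sets of Neumann, Robin and Steklov eigenvalues, and they can be chosen arbitrarily close to a ball. The proof transplants eigenfunctions by means of the quaternionic Hopf map in place of reflections, so that no corners arise. We also show that the frequencies of a smooth drum do not determine its homotopy type. The method does not preserve multiplicities in general.
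\end{abstract}

\maketitle

\section{Introduction}

Kac~\cite{Kac} asked whether the tones of a drum reveal its shape. We study this question for drums without corners. Let $\Omega\subset\R^n$ be a bounded domain with smooth boundary, and let $\Delta$ be the non-negative Laplacian. The problem
\begin{equation}\label{eq:Dirichlet}
\begin{array}{rcll}
\Delta u&=&\lambda u&\text{in }\Omega\\
u&=&0&\text{on }\partial\Omega
\end{array}
\end{equation}
has eigenvalues $0<\lambda_1<\lambda_2\leq\lambda_3\leq\ldots$, whose square roots are the frequencies of the drum $\Omega$. Two domains are \emph{isospectral} if these sequences coincide. Following~\cite{LMNR}, we call them \emph{eigenvalue equivalent} if the sets $\{\lambda_1,\lambda_2,\ldots\}$ coincide, that is, if every frequency of either drum is a frequency of the other.

Gordon, Webb and Wolpert~\cite{GWW} found isospectral planar domains by means of Sunada's method~\cite{Sunada}. Their examples and those of Buser et al.~\cite{BCDS} are assembled from mirror images of a building block, and eigenfunctions are transplanted from one domain to the other. Herbrich~\cite{Herbrich} characterized this kind of transplantability by monomial relations in finite groups, and used it to exhibit many inaudible properties of drums. The planar examples have corners. The convex examples in dimension $n\geq4$, due to Urakawa~\cite{Urakawa} and to Gordon and Webb~\cite{GW}, have edges. The isospectral balls of Gordon~\cite{Gordon01} and Schueth~\cite{Schueth} are smooth, but they are not flat.

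For smooth Euclidean domains, the known results on~\eqref{eq:Dirichlet} point towards uniqueness. For instance, the spectrum determines generic analytic domains with suitable mirror symmetries within their class~\cite{Zelditch,HZ10}, and it determines ellipses of small eccentricity~\cite{HZ22}. Hu, Shi and Tang~\cite{HST} recently constructed strictly convex planar domains with equal Steklov spectra, but their argument uses a conformal invariance that~\eqref{eq:Dirichlet} lacks. To our knowledge, no two non-congruent smooth bounded Euclidean domains were known to have the same frequencies, in any dimension.

\begin{MainTheorem}
For every $n\geq24$, there are $2^{\lfloor n/24\rfloor}$ pairwise non-congruent bounded convex domains in $\R^n$ with the following properties.
\begin{enumerate}
\item Their boundaries are real-analytic and have positive principal curvatures. They can be chosen arbitrarily $C^\infty$-close to the unit sphere.
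\item They have the same set of Dirichlet eigenvalues.
\item They have the same set of Neumann eigenvalues, the same set of Robin eigenvalues for each value of the Robin parameter, and the same set of Steklov eigenvalues.
\item They have the same volume, boundary area and heat content.
\end{enumerate}
\end{MainTheorem}

This falls short of Kac's problem for smooth drums in two respects. Kac worked in the plane, and he counted eigenvalues with multiplicity. We do not claim that our domains are isospectral, and Section~\ref{sub:mult} shows that our construction can change multiplicities. The existence of non-congruent isospectral smooth domains is not settled here.

In Section~\ref{sec:trans}, we take $\R^8$ with its Hopf map $h\colon\R^8\to\R^5$ as the building block. No isometry of $\R^8$ induces the antipodal map of $\R^5$. Nevertheless, $f\circ h\mapsto f\circ(-h)$ is a symmetry of the Laplacian on functions that are constant along the fibers of $h$. This yields a transplantation between certain domains, which only applies to a small part of their eigenfunctions. In Section~\ref{sec:vectors}, we show that this part meets every eigenspace, provided that the block being modified has a twin in each of the two domains.

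Several ingredients are borrowed. Our domains are defined by the Clifford systems of Ferus, Karcher and M\"unzner~\cite{FKM}, who also introduced the trace invariant by which we tell them apart. Radeschi~\cite{Radeschi} observed that inequivalent Clifford systems yield foliations with isometric leaf spaces. Changing the sign of a summand of a Clifford module also underlies the curved isospectral manifolds of Gordon~\cite{Gordon93} and Szab\'o~\cite{Szabo}. Comparing spectra through fixed vectors is the idea behind the versions of Sunada's method due to Pesce~\cite{Pesce} and Sutton~\cite{Sutton}. Leininger et al.~\cite{LMNR} obtained eigenvalue equivalent covering spaces by asking only whether fixed vectors exist. What is new here is a way of making these ideas work for the Euclidean metric.

Section~\ref{sec:inaudible} contains the examples:
\begin{itemize}
\item Section~\ref{sub:convex}: The convex domains of the Main Theorem.
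\item Section~\ref{sub:homotopy}: Eigenvalue equivalent analytic domains in $\R^n$, $n\geq32$, that are not homotopy equivalent.
\item Section~\ref{sub:mult}: Eigenvalue equivalent convex domains for which any prescribed number of initial eigenvalues agree with multiplicity, and others that are not isospectral.
\end{itemize}

\section{Transplantation along Hopf fibers}\label{sec:trans}

Let $\HH$ denote the quaternions with the inner product $\langle c,d\rangle=\operatorname{Re}(\bar cd)$. We identify $\R^8$ with $\HH^2$ and $\R^5$ with $\R\oplus\HH$.

\begin{defn}
A \emph{block} is a copy of $\HH^2$, on which the group $K=\Sp(1)$ of unit quaternions acts by left multiplication. For $x=(x',x'')\in\HH^2$ and $p=(t,c)\in\R\oplus\HH$, let
\[
h(x)=\bigl(|x'|^2-|x''|^2,\;2\,\overline{x'}x''\bigr)
\qquad\text{and}\qquad
P_p\,x=(tx'+x''\bar c,\;x'c-tx'').
\]
We call $h$ the \emph{Hopf map}.
\end{defn}

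Let $e_0=(1,0)$, $e_1=(0,1)$, $e_2=(0,\mathbf i)$, $e_3=(0,\mathbf j)$ and $e_4=(0,\mathbf k)$ be the standard basis of $\R^5$. We write $h_i=\langle e_i,h\rangle$ and $P_i=P_{e_i}$.

\begin{lem}\label{lem:Hopf}
The Hopf map has the following properties.
\begin{enumerate}
\item We have $|h(x)|=|x|^2$ and $\langle p,h(x)\rangle=\langle P_px,x\rangle$. The maps $P_p$ are symmetric and traceless, they depend linearly on $p$, and they commute with $K$. Moreover,
\begin{equation}\label{eq:Clifford}
P_pP_q+P_qP_p=2\langle p,q\rangle I\qquad\text{and}\qquad P_0P_1P_2P_3P_4=-I.
\end{equation}
\item We have $\langle\nabla h_i,\nabla h_j\rangle=4|x|^2\delta_{ij}$. The map $h$ is a proper surjection whose fibers are the $K$-orbits, and it is a submersion away from $0$.
\item The map
\[
J(x',x'')=\Bigl(\frac{|x''|}{|x'|}\,x',\;-\frac{|x'|}{|x''|}\,x''\Bigr),
\]
defined almost everywhere, preserves Lebesgue measure and satisfies $h\circ J=-h$.
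\end{enumerate}
\end{lem}

\begin{proof}
1) The statements preceding~\eqref{eq:Clifford} follow from the definitions, since right multiplication by $c$ has right multiplication by $\bar c$ as its adjoint. A direct computation gives $P_p^2=|p|^2I$, which polarizes to the first relation. Further, $P_1P_2\,x=(x'\mathbf i,-x''\mathbf i)$ and $P_3P_4\,x=(x'\mathbf i,x''\mathbf i)$. Hence $P_1P_2P_3P_4=-P_0$, which is the second relation.

2) The first claim follows from $\nabla h_i=2P_ix$ and~\eqref{eq:Clifford}, and it shows that $h$ is a submersion away from $0$. If $|p|=1$, then $P_p$ is a traceless involution and therefore fixes a unit vector $x$. We get $\langle p,h(x)\rangle=1=|h(x)|$, so $h(x)=p$. As $h$ is homogeneous, it is proper and surjective. It is clearly $K$-invariant. Conversely, suppose that $h(x)=h(\xi)\neq0$. Then $|x'|=|\xi'|$ and $|x''|=|\xi''|$. If $x'\neq0$, then $g=\xi'(x')^{-1}$ lies in $K$, and $\overline{x'}x''=\overline{\xi'}\xi''$ yields $\xi''=gx''$. The case $x''\neq0$ is analogous.

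3) In polar coordinates on the two copies of $\HH$, the map reads $(r',\theta',r'',\theta'')\mapsto(r'',\theta',r',-\theta'')$. It preserves the density $(r'r'')^3$ and reverses the sign of both components of $h$.
\end{proof}

We now combine $N$ blocks with $m\geq0$ further coordinates. Let $n=8N+m$, and write points of $\R^n$ as $w=(x,y)$ with $x=(x_1,\ldots,x_N)\in(\HH^2)^N$ and $y\in\R^m$. For $a+b=N$, let
\[
Q_{a,b}(x)=h(x_1)+\cdots+h(x_a)-h(x_{a+1})-\cdots-h(x_N).
\]
Then $|Q_{a,b}(x)|\leq|x|^2$ and $\langle p,Q_{a,b}(x)\rangle=\langle P^{a,b}_px,x\rangle$, where $P_p^{a,b}$ acts as $P_p$ on the first $a$ blocks and as $-P_p$ on the others. These maps are traceless and satisfy the first relation in~\eqref{eq:Clifford}. The second relation gives
\begin{equation}\label{eq:trace}
\Tr\bigl(P^{a,b}_0P^{a,b}_1P^{a,b}_2P^{a,b}_3P^{a,b}_4\bigr)=-8(a-b).
\end{equation}

\begin{defn}\label{def:profile}
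Let $\pi_{a,b}(x,y)=(|x|^2,Q_{a,b}(x),y)$. A continuous function $\Phi\colon\R\times\R^5\times\R^m\to\R$ is called a \emph{profile} if, for all $a,b\geq1$ with $a+b=N$, the function $F_{a,b}=\Phi\circ\pi_{a,b}$ satisfies the following conditions.
\begin{enumerate}
\item The set $\{F_{a,b}\leq0\}$ is compact.
\item Near its zero set, $F_{a,b}$ is smooth with non-vanishing gradient.
\end{enumerate}
The \emph{drums of $\Phi$} are the sets $\Omega_{a,b}=\{F_{a,b}<0\}$.
\end{defn}

We treat all boundary conditions at once. Fix a closed set $C\subset\R\times\R^5\times\R^m$. For $\Omega=\Omega_{a,b}$, let $\partial_D\Omega=\partial\Omega\cap\pi_{a,b}^{-1}(C)$, and let $V$ be the closure in $H^1(\Omega)$ of the restrictions of functions in $C_c^\infty(\R^n\setminus\partial_D\Omega)$. Given $(\sigma,\lambda)\in\R^2$, we look for $u\in V$ such that
\begin{equation}\label{eq:weak}
\int_\Omega\langle\nabla u,\nabla v\rangle+\sigma\int_{\partial\Omega}uv=\lambda\int_\Omega uv\qquad\text{for all }v\in V.
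\end{equation}
If $C$ is the whole space, this is~\eqref{eq:Dirichlet}. If $C=\varnothing$, it is the Robin problem, which specializes to the Neumann problem for $\sigma=0$ and to the Steklov problem with eigenvalue $-\sigma$ for $\lambda=0$. Other choices of $C$ give the broken drums of~\cite{Herbrich}. In each case, the solutions form a finite-dimensional space, because $H^1(\Omega)$ maps compactly to $L^2(\Omega)$ and to $L^2(\partial\Omega)$.

\begin{TransplantationTheorem}
Let $a\geq2$ and $b\geq1$. Let $\Omega=\Omega_{a,b}$ and $\widehat\Omega=\Omega_{a-1,b+1}$ be drums of the same profile, with form domains $V$ and $\widehat V$. Let $K$ and $J$ act on the block $x_a$. Then $Tu=u\circ J$ defines a linear bijection
\[
T\colon V^K\longrightarrow\widehat V^K
\]
between the subspaces of $K$-invariant functions, and it preserves each of the three integrals in~\eqref{eq:weak}. In particular, $T$ and $T^{-1}$ take $K$-invariant solutions of~\eqref{eq:weak} to solutions with the same $(\sigma,\lambda)$.
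\end{TransplantationTheorem}

\begin{proof}
Write $w=(x_a,w')$ and $Z=\{x_a=0\}$. By Lemma~\ref{lem:Hopf}, a $K$-invariant function has the form $u(w)=f(h(x_a),w')$, and
\[
(Tu)(w)=f(-h(x_a),w').
\]
This formula defines $Tu$ at every point. It shows that $T$ is an involution which respects products, continuity, compact supports, and smoothness away from $Z$. Since $J$ preserves measure,
\begin{equation}\label{eq:measure}
\int_{\R^n}T\varphi=\int_{\R^n}\varphi\qquad\text{for all integrable $K$-invariant }\varphi.
\end{equation}
Wherever $u$ is smooth off $Z$, the chain rule and Lemma~\ref{lem:Hopf} give
\[
|\nabla u|^2=4|z|\,|\nabla_zf|^2+|\nabla_{w'}f|^2,\qquad z=h(x_a).
\]
The right-hand side keeps its form under $z\mapsto-z$. Hence
\begin{equation}\label{eq:gradient}
|\nabla Tu|^2=T\bigl(|\nabla u|^2\bigr).
\end{equation}
Finally, $T$ takes the components of $\pi_{a,b}$ to those of $\pi_{a-1,b+1}$. It therefore takes $F=F_{a,b}$ to $\widehat F=F_{a-1,b+1}$, and the indicator functions of $\Omega$ and $\partial_D\Omega$ to those of $\widehat\Omega$ and $\partial_D\widehat\Omega$.

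Let $\mathcal D$ be the space of $K$-invariant functions in $C_c^\infty(\R^n\setminus(Z\cup\partial_D\Omega))$, and define $\widehat{\mathcal D}$ likewise. By the above, $T\mathcal D=\widehat{\mathcal D}$. For $u\in\mathcal D$, equations~\eqref{eq:measure} and~\eqref{eq:gradient} yield
\[
\int_{\widehat\Omega}(Tu)^2=\int_\Omega u^2\qquad\text{and}\qquad\int_{\widehat\Omega}|\nabla Tu|^2=\int_\Omega|\nabla u|^2.
\]
Together with the coarea formula, they also yield
\[
\int_{\partial\widehat\Omega}(Tu)^2
=\lim_{\delta\to0}\frac1\delta\int_{\{0<\widehat F<\delta\}}(Tu)^2|\nabla\widehat F|
=\lim_{\delta\to0}\frac1\delta\int_{\{0<F<\delta\}}u^2|\nabla F|
=\int_{\partial\Omega}u^2.
\]

Next, we check that the restrictions of functions in $\mathcal D$ are dense in $V^K$. Approximate a given element of $V^K$ by a function in $C_c^\infty(\R^n\setminus\partial_D\Omega)$. Multiply this function by $\chi(|x_a|/\delta)$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. As $Z$ has codimension $8$, this changes the function by $O(\delta^3)$ in $H^1$. Averaging over $K$ then gives an element of $\mathcal D$ and does not increase the error. The same argument applies to $\widehat{\mathcal D}$. Thus $T$ is an isometry of $V^K$ onto $\widehat V^K$. By the trace theorem and polarization, it preserves all three bilinear forms.

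Now let $u\in V^K$ solve~\eqref{eq:weak}, and let $v\in\widehat V$ have $K$-average $\bar v$. Each of the three forms is $K$-invariant. Its value on $(Tu,v)$ is therefore its value on $(Tu,\bar v)$, which is the value of the corresponding form on $(u,T^{-1}\bar v)$. Hence $Tu$ solves~\eqref{eq:weak} on $\widehat\Omega$. The argument for $T^{-1}$ is the same.
\end{proof}

\section{Transplantability and invariant vectors}\label{sec:vectors}

The Transplantation Theorem only concerns $K$-invariant eigenfunctions. To reach all eigenvalues, we use that two blocks of equal sign can be rotated into each other. Let $\Sp(2)$ be the group of unitary quaternionic $2\times2$ matrices.

\begin{lem}\label{lem:fixed}
Every non-zero continuous finite-dimensional representation of $\Sp(2)$ contains a non-zero vector that is fixed by the subgroup $K=\{\operatorname{diag}(1,g)\mid g\in\Sp(1)\}$.
\end{lem}

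\begin{proof}
After complexifying, it suffices to consider the irreducible unitary representation $W_\mu$ with highest weight $\mu$. Call $\mu$ \emph{good} if $W_\mu^K\neq0$. The weight $0$ is good.

The two fundamental weights are good as well. The first one belongs to $\C^4$, which restricts to $K$ as the sum of a trivial $\C^2$ and the standard $\C^2$. The second one belongs to the complement of the invariant line in $\Lambda^2\C^4$, and $(\Lambda^2\C^4)^K$ has dimension $2$.

It remains to show that a sum of good weights $\mu$ and $\nu$ is good. Choose non-zero vectors $v\in W_\mu^K$ and $v'\in W_\nu^K$, as well as highest weight vectors $v_\mu$ and $v_\nu$. By irreducibility, neither of the real-analytic functions $g\mapsto\langle v,gv_\mu\rangle$ and $g\mapsto\langle v',gv_\nu\rangle$ vanishes identically. Since $\Sp(2)$ is connected, the same holds for their product
\[
g\mapsto\langle v\otimes v',\,g(v_\mu\otimes v_\nu)\rangle.
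\]
The vectors $g(v_\mu\otimes v_\nu)$ span a copy of $W_{\mu+\nu}$ in $W_\mu\otimes W_\nu$. The orthogonal projection of $v\otimes v'$ to this copy is therefore non-zero, and it is fixed by $K$.
\end{proof}

\begin{thm}\label{thm:equivalence}
Fix a profile $\Phi$ and a closed set $C$ as above. The set of $(\sigma,\lambda)$ for which~\eqref{eq:weak} has a non-zero solution on $\Omega_{a,b}$ is the same for all $a,b\geq1$ with $a+b=N$. These drums also have the same volume, boundary area and heat content.
\end{thm}

\begin{proof}
It suffices to compare $\Omega=\Omega_{a,b}$ with $\widehat\Omega=\Omega_{a-1,b+1}$ for $a\geq2$ and $b\geq1$.

Given two blocks $x_i$ and $x_j$, form the column vectors $\xi=(x_i',x_j')^T$ and $\eta=(x_i'',x_j'')^T$. Then
\[
|x_i|^2+|x_j|^2=|\xi|^2+|\eta|^2\qquad\text{and}\qquad h(x_i)+h(x_j)=\bigl(|\xi|^2-|\eta|^2,\;2\xi^*\eta\bigr).
\]
Both expressions are invariant under the orthogonal action $(\xi,\eta)\mapsto(g\xi,g\eta)$ of $\Sp(2)$. The subgroup in Lemma~\ref{lem:fixed} acts as $K$ on the block $x_j$ and trivially on the others.

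The blocks $x_{a-1}$ and $x_a$ enter $Q_{a,b}$ with the same sign. The action with $(i,j)=(a-1,a)$ thus preserves $\pi_{a,b}$, and hence the space of solutions of~\eqref{eq:weak} on $\Omega$. If this space is non-zero, then Lemma~\ref{lem:fixed} provides a non-zero solution that is $K$-invariant in the block $x_a$. The Transplantation Theorem turns it into a non-zero solution on $\widehat\Omega$.

Conversely, the blocks $x_{a+1}$ and $x_a$ enter $Q_{a-1,b+1}$ with the same sign. We repeat the argument on $\widehat\Omega$ with $(i,j)=(a+1,a)$ and $T^{-1}$.

Since $T1=1$, the Transplantation Theorem with $C=\varnothing$ gives equal volumes and boundary areas. Moreover, $T$ is a unitary map $L^2(\Omega)^K\to L^2(\widehat\Omega)^K$ that identifies the Dirichlet forms. It therefore intertwines the Dirichlet heat semigroups on these subspaces, and the heat contents $\langle e^{-t\Delta}1,1\rangle$ agree for all $t>0$.
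\end{proof}

\section{Inaudible properties}\label{sec:inaudible}

\subsection{The frequencies do not determine the shape of a smooth convex drum}\label{sub:convex}

We prove the Main Theorem. Let $r\geq1$ and $n\geq24r$. Write
\[
\R^n=X_1\oplus\cdots\oplus X_r\oplus\R^{n-24r},
\]
where $X_i$ consists of three blocks $x^i_1,x^i_2,x^i_3$. For each $i$, choose a basis $p_{i1},\ldots,p_{i5}$ of $\R^5$ consisting of unit vectors. We require the $10r$ numbers $\langle p_{ik},p_{il}\rangle$ with $k<l$ to be pairwise distinct, which holds for a generic choice. For $s\in\{\pm1\}^r$ and $\varepsilon>0$, let
\begin{equation}\label{eq:example}
\begin{aligned}
Q^i_s&=h(x^i_1)+s_i\,h(x^i_2)-h(x^i_3),\\
F_s(w)&=|w|^2-1+\varepsilon\prod_{i=1}^r\prod_{k=1}^5\bigl|Q^i_s-p_{ik}\bigr|^2,
\end{aligned}
\end{equation}
and let $\Omega_s=\{F_s<0\}$.

\begin{proof}[Proof of the Main Theorem]
The set $\{F_s\leq0\}$ lies in the closed unit ball. Choose $\varepsilon<1$ so small that the Hessian of every $F_s$ is at least $I$ on this ball. Since $F_s(0)=\varepsilon-1<0$, the set $\Omega_s$ is a convex domain, and $\nabla F_s$ does not vanish on its boundary. This boundary is real-analytic and has positive principal curvatures. By the implicit function theorem, it converges smoothly to the unit sphere as $\varepsilon\to0$. This proves~(1).

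Suppose that $s$ and $\widehat s$ differ only in their $i$th entries. Regard $X_i$ as $N=3$ blocks, and all other coordinates as the variable $y$. Then $\Omega_s$ and $\Omega_{\widehat s}$ are the drums $\Omega_{2,1}$ and $\Omega_{1,2}$ of one profile, in some order. Changing one sign at a time, we obtain (2), (3) and (4) from Theorem~\ref{thm:equivalence}.

It remains to show that $\Omega_s$ and $\Omega_{\widehat s}$ are congruent only if $s=\widehat s$. Both domains are symmetric about the origin, which is therefore their centroid. Hence any congruence is an orthogonal map $A$. We determine the set in which $\partial\Omega_s$ touches the unit sphere.

Let $P^i_p$ be the symmetric map on $X_i$ that represents the quadratic form $\langle p,Q^i_s\rangle$. Thus $P^i_p=P^{2,1}_p$ if $s_i=1$, and $P^i_p=P^{1,2}_p$ if $s_i=-1$. Let $E_{ik}\subset X_i$ be the $12$-dimensional fixed space of the involution $P^i_{p_{ik}}$. A unit vector $w$ lies on $\partial\Omega_s$ if and only if $Q^i_s=p_{ik}$ for some $i$ and $k$. Since
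\[
\langle p_{ik},Q_s^i\rangle=\langle P^i_{p_{ik}}x^i,x^i\rangle\qquad\text{and}\qquad|Q_s^i|\leq|x^i|^2\leq1,
\]
this equation holds precisely if $w\in E_{ik}$. The contact set is therefore the union of the unit spheres of the $5r$ subspaces $E_{ik}$. These spheres are disjoint: the $X_i$ are mutually orthogonal, and $Q^i_s$ takes different values on the spheres in $X_i$. So they are the connected components of the contact set. If hats denote the corresponding objects for $\widehat s$, then
\[
AE_{ik}=\widehat E_{\tau(i,k)}
\]
for some permutation $\tau$ of the index pairs.

Let $\Pi_{ik}$ be the orthogonal projection onto $E_{ik}$. It equals $\frac12(I+P^i_{p_{ik}})$ on $X_i$ and vanishes on $X_i^\perp$. By~\eqref{eq:Clifford},
\[
\Tr(\Pi_{ik}\Pi_{jl})=
\begin{cases}
6\bigl(1+\langle p_{ik},p_{il}\rangle\bigr)&\text{if }i=j,\\
0&\text{otherwise},
\end{cases}
\]
and the same formula holds for $\widehat s$. The values with $i=j$ and $k<l$ are positive and pairwise distinct. Hence $\tau$ preserves each of the sets $\{(i,k),(i,l)\}$, which forces $\tau$ to be the identity.

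As $X_i=E_{i1}\oplus E_{i2}$, the map $A$ preserves $X_i$. On this space, we have $AP^i_pA^{-1}=\widehat P^i_p$ for $p=p_{i1},\ldots,p_{i5}$, and by linearity for all $p\in\R^5$. Now~\eqref{eq:trace} gives $-8s_i=-8\widehat s_i$. Thus $s=\widehat s$, and taking $r=\lfloor n/24\rfloor$ completes the proof.
\end{proof}

\subsection{The frequencies do not determine the homotopy type of a smooth drum}\label{sub:homotopy}

The following domains are tubes around focal manifolds of the isoparametric families in~\cite{FKM}. The topology of these manifolds was determined by Wang~\cite{Wang}, and we include the short argument that we need.

\begin{thm}
For every $n\geq32$, there are two bounded domains in $\R^n$ with real-analytic boundary that satisfy (2), (3) and (4) of the Main Theorem and are not homotopy equivalent.
\end{thm}

\begin{proof}
Let $N=4$ and $m=n-32$, and consider
\[
\Phi(\rho,z,y)=(|z|-1)^2+\rho-|z|+|y|^2-\tfrac12 .
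\]
Fix $a$ and $b$, and drop them from the notation. If $Q(x)=0$, then $F\geq\frac12$, so we may restrict to the set $\{Q\neq0\}$. There, let $p=Q(x)/|Q(x)|$, and write $x=x_++x_-$ with $P_px_\pm=\pm x_\pm$. For $q\perp p$, the map $P_q$ interchanges the two eigenspaces of $P_p$. Hence
\[
\langle p,Q(x)\rangle=|x_+|^2-|x_-|^2\qquad\text{and}\qquad\langle q,Q(x)\rangle=2\langle P_qx_+,x_-\rangle .
\]
It follows that $\{Q\neq0\}$ is parametrized real-analytically by the following data:
\begin{itemize}
\item a point $(p,e)$ of the manifold $M_{a,b}=\{(p,e)\in S^4\times S^{31}\mid P_pe=e\}$,
\item a vector $x_-$ with $P_px_-=-x_-$ that is orthogonal to $P_qe$ for all $q\perp p$,
\item a number $t=|Q(x)|>0$ and a vector $y\in\R^m$.
\end{itemize}
Here $x_+=(t+|x_-|^2)^{1/2}e$, and the admissible vectors $x_-$ form a vector bundle of rank $12$ over $M_{a,b}$. In these coordinates,
\[
F=(t-1)^2+2|x_-|^2+|y|^2-\tfrac12 .
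\]
Thus $\Phi$ is a profile, and $\Omega_{a,b}$ is an open ball bundle over $M_{a,b}$ with real-analytic boundary. In view of Theorem~\ref{thm:equivalence}, it suffices to show that $M_{2,2}$ and $M_{3,1}$ are not homotopy equivalent.

Let $\gamma$ be the vector bundle over $S^4$ whose fiber at $p$ is the fixed space of $P_p$ on a single block. It is a quaternionic line bundle whose sphere bundle is $h\colon S^7\to S^4$. Its Euler class therefore generates $H^4(S^4;\mathbb Z)$, and $p_1(\gamma)=-2c_2(\gamma)$ is twice a generator. The manifold $M_{a,b}$ is the sphere bundle of $\zeta=\gamma^{\oplus a}\oplus(\gamma^\perp)^{\oplus b}$. Since $\gamma\oplus\gamma^\perp$ is trivial, we have $p_1(\zeta)=(a-b)\,p_1(\gamma)$.

The tangent bundle of $M_{a,b}$ is stably isomorphic to the pullback of $\zeta$. Pullback is an isomorphism on $H^4$, because the fiber is $S^{15}$. Hence $p_1(M_{a,b})$ is $\pm2(a-b)$ times a generator of $H^4(M_{a,b};\mathbb Z)$. This class vanishes modulo $3$ for $M_{2,2}$, but not for $M_{3,1}$. The Pontryagin classes of a closed oriented manifold, reduced modulo $3$, are homotopy invariants~\cite[\S19]{MS}.
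\end{proof}

\subsection{What the multiplicities reveal}\label{sub:mult}

Counting multiplicities up to a prescribed index does not restore uniqueness.

\begin{prop}
Let $n\geq25$ and $L\in\mathbb N$. There are two non-congruent bounded convex domains in $\R^n$, with real-analytic boundaries of positive curvature, that satisfy (2), (3) and (4) of the Main Theorem and whose first $L$ Dirichlet eigenvalues agree with multiplicity.
\end{prop}

\begin{proof}
Let $F_\pm$ and $\Omega_\pm\subset\R^{n-1}$ be given by~\eqref{eq:example} with $r=1$. For $0<\delta^2<\frac12$, let
\[
\Omega_\pm^\delta=\{(w,t)\in\R^{n-1}\times\R\mid F_\pm(w)+\delta^2t^2<0\}.
\]
These are the two drums of a profile with $N=3$, and they are convex with boundaries as claimed. On the unit ball, we have $F_\pm(w)\geq F_\pm(0)+\frac12|w|^2$. The points of $\overline{\Omega^\delta_\pm}$ that are farthest from the centroid therefore lie on the $t$-axis. A congruence would preserve this axis and restrict to a congruence between $\Omega_+$ and $\Omega_-$, which does not exist.

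Let $K$ act on the middle block. Suppose that $u\in H^1_0(\Omega_\pm^\delta)$ has $K$-average $0$. Almost every slice $u(\cdot,t)$ lies in $H^1_0(\Omega_\pm)$, and it is orthogonal to the first eigenfunction of $\Omega_\pm$ because the latter is $K$-invariant. So the Rayleigh quotient of $u$ is at least $\lambda_2(\Omega_\pm)$.

On the other hand, choose $\varphi\in C_c^\infty(\Omega_\pm)$ with Rayleigh quotient $R<\lambda_2(\Omega_\pm)$, and choose $c>0$ such that $F_\pm<-c^2$ on its support. The test functions $\varphi(w)\psi(t)$ with $\psi\in H_0^1(-c/\delta,c/\delta)$ show that
\[
\lambda_L(\Omega^\delta_\pm)\leq R+(L\pi\delta/2c)^2 .
\]
For small $\delta$, this is less than $\lambda_2(\Omega_\pm)$. The first $L$ eigenspaces of both domains then consist of $K$-invariant functions, and the Transplantation Theorem identifies the $K$-invariant spectra with multiplicity.
\end{proof}

Finally, we show that Theorem~\ref{thm:equivalence} cannot be upgraded to isospectrality. In particular, the frequencies of a smooth convex drum do not determine their own multiplicities.

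\begin{prop}
Let $n=8N$ with $N\geq4$, and let $a,b,\widehat a,\widehat b\geq1$ satisfy $a+b=\widehat a+\widehat b=N$ and $ab\neq\widehat a\widehat b$. For all sufficiently small $\varepsilon>0$, the convex domains
\[
\{|x|^2+\varepsilon|Q_{a,b}(x)|^2<1\}\qquad\text{and}\qquad\{|x|^2+\varepsilon|Q_{\widehat a,\widehat b}(x)|^2<1\}
\]
are eigenvalue equivalent, but not isospectral.
\end{prop}

\begin{proof}
Convexity follows as in Section~\ref{sub:convex}, and eigenvalue equivalence follows from Theorem~\ref{thm:equivalence}. We drop $a$ and $b$ from the notation and study the limit $\varepsilon\to0$.

Let $\mu$ be the lowest Dirichlet eigenvalue of the unit ball that belongs to spherical harmonics of degree $2$. Bessel functions of distinct non-negative integer orders have no common positive zero~\cite[\S15.28]{Watson}. The eigenspace of $\mu$ therefore consists of the functions $f(|x|)\,Y_X(x)$. Here $f$ is fixed, $Y_X(x)=\langle Xx,x\rangle$, and $X$ is symmetric and traceless.

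At $\varepsilon=0$, the boundary moves with outward normal velocity $-\frac12|Q|^2$. By Hadamard's formula for multiple eigenvalues~\cite[Theorem 2.5.8]{Henrot}, the right derivatives of the eigenvalues issuing from $\mu$ are the eigenvalues of the form $\int_{S^{n-1}}|Q|^2Y_X^2$ relative to $\int_{S^{n-1}}Y_X^2$, up to a positive factor depending only on $n$. By homogeneity, we may replace these integrals by standard Gaussian expectations. Wick's formula gives $\mathbb E\,Y_X^2=2\Tr X^2$ and
\[
\mathbb E\bigl(\langle P_ix,x\rangle^2\,Y_X^2\bigr)=(4n+32)\Tr X^2+8(\Tr P_iX)^2+16\Tr(P_iXP_iX).
\]
Up to an affine change depending only on $n$, the derivatives are thus the eigenvalues of the self-adjoint operator
\[
\mathcal L X=\sum_{i=0}^4P_iXP_i+\frac12\sum_{i=0}^4\Tr(P_iX)\,P_i
\]
on traceless symmetric matrices.

The five maps $X\mapsto P_iXP_i$ are commuting involutions. By~\eqref{eq:Clifford}, their product equals $+1$ on the matrices that preserve the splitting $\R^{8a}\oplus\R^{8b}$. It equals $-1$ on the off-diagonal ones, which form a space of dimension $64ab$. The sum of the five involutions therefore has eigenvalues in $\{5,1,-3\}$ on the first space and in $\{3,-1,-5\}$ on the second.

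The remaining term of $\mathcal L$ vanishes on the orthogonal complement of $P_0,\ldots,P_4$. These five matrices lie in the first space and satisfy $\mathcal LP_i=(4N-3)P_i$. Hence exactly $64ab$ eigenvalues of $\mathcal L$ are congruent to $3$ modulo $4$. As $ab\neq\widehat a\widehat b$, the two ordered lists of derivatives differ, and so do the two spectra for all small $\varepsilon>0$.
\end{proof}

\end{document}
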